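\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Finite-Time Singularities of the M\"obius Gradient Flow\\ in General Knot Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $L^2$-gradient flow of O'Hara's M\"obius energy becomes singular in finite time for an open set of smooth initial curves in every non-trivial knot class. The proof applies to the unit tangent of the curve a quadratic structure and a fixed-time analysis resembling those used for the half-harmonic gradient flow in \cite{W}. Its main step is a compactness theorem: if the energy and the $L^2$-norm of its gradient stay bounded, then a knot can only shrink to a point on a round circle.
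\end{abstract}

\tableofcontents

\section{Introduction}

This paper addresses the question whether the gradient flow of the M\"obius energy exists for all times. For curves in the plane, the answer is known:

\begin{thm}[Blatt \cite{B4}]\label{planar}
The M\"obius gradient flow of a smooth closed embedded plane curve exists for all times and converges to a round circle.
\end{thm}

We first recall the objects involved. A \emph{knot} is an oriented embedded closed $C^3$-curve $\gamma:\R/L\Z\to\R^3$, parametrised by arc length, with unit tangent $u=\gamma'$. Its M\"obius energy \cite{OH} is:
\[
E(\gamma):=\iint\Big(\frac1{|\gamma(s)-\gamma(t)|^2}-\frac1{|s-t|^2}\Big)\,ds\,dt,
\]
where $|s-t|$ is the distance in $\R/L\Z$. For smooth knots, the $L^2$-gradient of $E$ is the normal field:
\[
\cH\gamma(s)=2\,P.V.\int\Big(2\,\frac{(\gamma(t)-\gamma(s))^\perp}{|\gamma(t)-\gamma(s)|^2}-\gamma''(s)\Big)\frac{dt}{|\gamma(t)-\gamma(s)|^2},
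\]
where $\perp$ denotes the component orthogonal to $u(s)$, see \cite{FHW,He}. Up to reparametrisation, the \emph{M\"obius gradient flow} is:
\begin{equation}\label{flow}
\partial_\tau\gamma=-\cH\gamma .
\end{equation}
Every smooth knot generates a unique smooth solution on a maximal interval $[0,T(\gamma))$, see \cite{He,B2}.

The energy prevents self-intersections. Being scale invariant, it does not prevent a knotted arc from shrinking to a point. Freedman, He and Wang \cite{FHW} overcame this difficulty to find minimisers in prime knot classes. Kusner and Sullivan \cite{KS} observed such shrinking numerically for composite knots and conjectured that these classes contain no minimisers. For the flow, Blatt proved convergence near local minimisers \cite{B2}, as well as an $\eps$-regularity theorem and the existence of blow-up profiles at possible singularities \cite{B4}. For O'Hara's subcritical energies, with a length term, he proved global existence \cite{B3}. To our knowledge, it has remained open whether \eqref{flow} has any singular solution. We shall prove:

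\begin{thm}\label{main}
Let $\gamma_0$ be a smooth knot of type $K_0$, possibly trivial, let $K_1$ be a non-trivial knot type and let $\eps>0$. There is a non-empty $C^2$-open set of smooth knots $\gamma$ of type $K_0\#K_1$, all within Hausdorff distance $\eps$ of $\gamma_0$, such that:
\[
T(\gamma)\le\eps .
\]
In particular, the M\"obius gradient flow develops finite-time singularities in every non-trivial knot class.
\end{thm}

We say that $\gamma_n$ \emph{converges} to $\gamma_\infty$ if the lengths converge, $L_n\to L\in(0,\infty)$, and $\gamma_n(L_n\cdot)\to\gamma_\infty(L\,\cdot)$ uniformly. The analytic core of Theorem \ref{main} is the following:

\begin{thm}\label{compact}
Let $\gamma_n$ be smooth knots with $E(\gamma_n)+\|\cH\gamma_n\|_{L^2}\le M$ which converge to a curve that is not a round circle. Then $(\gamma_n)$ is bounded in $C^{1,9/10}$. In particular, the limit has the knot type of $\gamma_n$ for all large $n$.
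\end{thm}

The circle has to be excluded, since M\"obius images of a knotted minimiser are critical and can converge to a round circle. We do not determine the rate or profile of the singularities. Our results say nothing about the flow of unknots, and they do not decide the conjecture of Kusner and Sullivan.

The method resembles Wettstein's treatment \cite{W} of the half-harmonic gradient flow in two respects. First, the constraint on the values of a map makes the error terms quadratic in its fractional gradient, see \cite[Section 4.1]{W} and \cite{MS}. Second, following Rivi\`ere \cite{R}, one freezes time and treats the velocity as an $L^2$-datum in an elliptic equation, see \cite[Section 4.2]{W}. Both have analogues for the $S^2$-valued map $u$. The relation between critical knots and the half-harmonic maps of \cite{DR} was found by Blatt, Reiter and Schikorra \cite{BRS}. In place of the change of gauge in \cite{W}, we use test fields that are conformal to second order along a line.

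The new feature is that the quadratic term has a sign. A small knotted arc is longer than its chord, and this excess length interacts with the excess length of the inverted remainder of the curve. Unless the remainder is a circle, shrinking the arc lowers the energy at a definite rate. Bounding a gradient from below near a bubbling configuration is in the spirit of Topping \cite{T}. The sign is opposite to the one that Bauer and Kuwert \cite{BK} achieve for connected sums of Willmore surfaces. Our decay estimate is a blow-up argument in the manner of Allard \cite{A}, written for the $L^2$-version of the flatness numbers of Jones \cite{J}.

Section 2 collects the basic estimates and defines the size of a knot. In Section 3, we rewrite the first variation and compute it in the model case of a flat neck. Section 4 treats general curves: we prove a regularity lemma in Section 4.1, apply it in Section 4.2 and deduce Theorem \ref{compact} in Section 4.3. Section 4.4 shows that a small knot cannot grow without a cost in energy, and Section 4.5 proves Theorem \ref{main}. The appendix contains a topological lemma.

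\section{Preliminaries}

Throughout, knots satisfy $E\le M$, and $C,c>0$ depend only on $M$ unless stated otherwise. We write $I_r(s)=[s-r,s+r]$ for $0<r\le L/2$ and $I_r=I_r(0)$. The mean of a function $F$ over $I$ is $F_I$, and $D_hF=F(\cdot+h)-F$. For a matrix $S$, we set $S[v]=v\cdot Sv$.

\subsection{The M\"obius Energy and the Fractional Gradient}

We use the following facts from \cite{OH,FHW}. There is $\Lambda=\Lambda(M)\ge1$ such that:
\begin{equation}\label{bilip}
|s-t|\le\Lambda|\gamma(s)-\gamma(t)| .
\end{equation}
The energy is continuous in $C^2$. For a smooth vector field $\phi$ on $\R^3$, the derivative of $E((\id+\tau\phi)\circ\gamma)$ at $\tau=0$ is:
\begin{equation}\label{firstvar}
\delta E(\phi)=\iint\Big(D\phi(p)[u(s)]+D\phi(q)[u(t)]-2\,\frac{v\cdot(\phi(p)-\phi(q))}{|p-q|}\Big)\frac{ds\,dt}{|p-q|^2},
\end{equation}
where $p=\gamma(s)$, $q=\gamma(t)$ and $v=(p-q)/|p-q|$. For smooth knots, $\delta E(\phi)=\int\cH\gamma\cdot\phi(\gamma)\,ds$.

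As in \cite{MS,W}, let:
\[
|d_{1/2}F|^2(s):=\int\frac{|F(s)-F(t)|^2}{|s-t|^2}\,dt,\qquad [F]^2:=\int|d_{1/2}F|^2\,ds .
\]
Since $|u|=1$, the distance of a mean of $u$ from the sphere is quadratic:
\begin{equation}\label{quad}
\omega(I):=1-|u_I|^2=\frac1{|I|}\int_I|u-u_I|^2\le\int_I|d_{1/2}u|^2 .
\end{equation}
If $I$ is the shorter interval between $s$ and $t$, then the integrand of $E$ equals $\omega(I)/|\gamma(s)-\gamma(t)|^2$. Moreover:
\[
\int\omega([s,s+h])\,ds=h^{-2}\int_0^h(h-t)\|D_tu\|_{L^2}^2\,dt .
\]
Integrating against $h^{-2}dh$, we recover the following estimates of \cite{B1}, the second for any knot satisfying \eqref{bilip}:
\begin{equation}\label{half}
[u]^2\le C(1+E),\qquad E\le C\Lambda^2[u]^2 .
\end{equation}

We record two consequences. First, for every $\delta>0$ there is a set $Z\subset\R/L\Z$ of at most $1+C/\delta$ points such that:
\begin{equation}\label{Z}
\omega(I)\le\delta\quad\text{whenever } I\cap Z=\emptyset .
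\end{equation}
Indeed, it suffices to cut $\R/L\Z$ into arcs on which $|d_{1/2}u|^2$ has integral at most $\delta$. Second, let $\gamma_n$ be knots with $\gamma_n(0)$ bounded and lengths bounded below. Then a subsequence converges locally uniformly, and the tangents converge in $L^2_{loc}$. The limit is parametrised by arc length and satisfies \eqref{bilip} and $[u]\le C$.

\subsection{Flatness Numbers}

We measure the distance of an arc from straight lines $\ell$ by:
\[
\beta(s,r):=\min_\ell\Big(r^{-3}\int_{I_r(s)}\dist(\gamma(t),\ell)^2\,dt\Big)^{1/2},
\]
and fix a minimising line $\ell(s,r)$. We have $\beta\le1$ and $\beta(s,r)^2\le C\omega(I_r(s))$.

Suppose that $I_r(s)\subset I_{r'}(s')$ with $r'\le Rr$. By Chebyshev's inequality and \eqref{bilip}, there are two points of $\gamma(I_r(s))$ at distance at least $r/(2\Lambda)$ from each other which lie within $C_Rr\beta(s',r')$ of both minimising lines. Hence, for all $p\in\R^3$:
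\begin{equation}\label{lines}
\big|\dist(p,\ell(s,r))-\dist(p,\ell(s',r'))\big|\le C_R\,\beta(s',r')\,\big(r+|p-\gamma(s)|\big).
\end{equation}
In particular, the angle between the lines is at most $C_R\beta(s',r')$.

We write points of $\R^3$ as $(x,y)\in\R\times\R^2$ and $\gamma=(x(s),y(s))$. A knot with $L\ge2$ is called \emph{$\eps$-normalised} if $\ell(0,1)$ is the $x$-axis, $x(0)=0\le x(1)$ and:
\[
\beta(0,R)\le\eps R^{9/10}\qquad\text{for }1\le R\le L/2 .
\]

\begin{lem}\label{campanato}
For an $\eps$-normalised knot and $1\le R\le L/2$, we have:
\begin{equation}\label{growth}
\int_{I_R}|y|^2\le C\eps^2R^{24/5}.
\end{equation}
If moreover $|t|\le R-1$, $\rho=2^{-k}\le1$ and $I=I_\rho(t)$, then:
\begin{equation}\label{osc}
\Big(\frac1{|I|}\int_I|y-y_I|^2\Big)^{1/2}\le C_R\,\rho\,\Big(\eps+\sum_{j=0}^k\beta(t,2^{-j})\Big).
\end{equation}
\end{lem}

\begin{proof}
For \eqref{growth}, sum \eqref{lines} along the lines $\ell(0,1),\ell(0,2),\ell(0,4),\dots,\ell(0,R)$. For \eqref{osc}, use the chain $\ell(0,1),\ell(0,R),\ell(t,1),\dots,\ell(t,\rho)$. It shows that the angle between $\ell(t,\rho)$ and the axis is at most $C_R$ times the bracket in \eqref{osc}. Now compare $\gamma$ on $I$ with its projection to $\ell(t,\rho)$.
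\end{proof}

\subsection{The Size of a Knot}

A \emph{witness} for $\gamma$ is the union $X$ of two loops in the complement of $\gamma$, with a common base point, which do not commute in the knot group. Non-trivial knots have witnesses, and we define:
\[
w(\gamma):=\inf\{\diam X\ |\ X\text{ is a witness for }\gamma\}.
\]
Homeomorphisms of $\R^3$ carry witnesses to witnesses. A $C^1$-small perturbation of $\gamma$ is induced by a map $\id+\chi$ with small Lipschitz constant of $\chi$, so $w$ is continuous in $C^1$. The complement of a graph in a cylinder has cyclic fundamental group. Therefore $w>0$, with a uniform lower bound on any family of knots that is bounded in $C^{1,9/10}$ and satisfies \eqref{bilip}.

The following lemma, proved in Appendix A, says that a curve is not flat at the scale of its smallest witnesses.

\begin{lem}\label{topo}
There is $\delta_1=\delta_1(M)>0$ with the following property. If $X$ is a witness with $d:=\diam X\le2w(\gamma)$ and $20\Lambda d\le L/2$, then for some $s$:
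\[
X\subset\overline{B}_{2d}(\gamma(s)),\qquad\omega(I_{20\Lambda d}(s))\ge\delta_1 .
\]
\end{lem}

\section{The First Variation near a Straight Line}

\subsection{Rewriting the First Variation}

Replacing both tangents in \eqref{firstvar} by the direction $v$ of the chord leads to the kernel:
\begin{align}
k_\phi(p,q)&:=\frac1{|p-q|^2}\Big(D\phi(p)[v]+D\phi(q)[v]-2\,\frac{v\cdot(\phi(p)-\phi(q))}{|p-q|}\Big)\label{k1}\\
&=\int_0^1a(1-a)\;v\cdot D^3\phi\big(q+a(p-q)\big)(v,v,v)\,da .\label{k2}
\end{align}
The second line is the error formula of the trapezoidal rule. It exhibits $k_\phi$ as a smooth function of $(p,q,v)$ which is even in $v$. The next lemma plays the role of the remainder estimates in \cite[Section 4.1]{W}.

\begin{lem}\label{rewrite}
Suppose that along $\gamma$ the symmetric part of $D\phi$ equals $\sigma\,\mathrm{Id}+S$, with $\sigma$ scalar. Then:
\[
\Big|\delta E(\phi)-\iint k_\phi(\gamma(s),\gamma(t))\,ds\,dt\Big|\le C\big(\|S\|_{L^\infty}+\|S\|_{L^2}^{1/2}\|S'\|_{L^2}^{1/2}\big).
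\]
\end{lem}

\begin{proof}
Let $U=u\otimes u$. As $u$ and $v$ are unit vectors, $\sigma$ drops out, and the difference equals:
\[
2\,P.V.\iint\frac{S(s):(U(s)-v\otimes v)}{|\gamma(s)-\gamma(t)|^2}\,ds\,dt .
\]
Let $I$ be the shorter interval between $s$ and $t$. Then:
\[
v\otimes v=u_I\otimes u_I+\omega(I)\,v\otimes v,\qquad U_I=u_I\otimes u_I+\big((u-u_I)\otimes(u-u_I)\big)_I ,
\]
so $|v\otimes v-U_I|\le2\omega(I)$ by \eqref{quad}. We may therefore replace the denominator by $|s-t|^2$ and $v\otimes v$ by $U_I$, with an error of at most $C\|S\|_{L^\infty}E$. Combining $t=s+h$ with $t=s-h$, we are left with:
\[
2\int_0^{L/2}h^{-3}\int_0^h\int D_aS:D_aU\,ds\,da\,dh .
\]
This is bounded by $\int_0^{L/2}a^{-2}\|D_aS\|_{L^2}\|D_aU\|_{L^2}\,da\le C[S][u]$. We conclude by \eqref{half} and $[S]^2\le C\|S\|_{L^2}\|S'\|_{L^2}$.
\end{proof}

Fix a radial $\zeta\in C_c^\infty(\{|y|<2\})$ with $\zeta=1$ for $|y|\le1$. For $f\in C_c^\infty(\R)$ and $g\in C_c^\infty(\R;\R^2)$, regarded as functions of $x$, define:
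\begin{align*}
\phi_f&:=\zeta(y)\big(f-\tfrac12|y|^2f'',\ f'y\big),\\
\psi_g&:=\zeta(y)\big(-y\cdot g',\ g+\tfrac12|y|^2g''-(y\cdot g'')y\big).
\end{align*}
On $\{|y|\le1\}$, a direct computation gives the following decompositions, where $\xi=(\xi_1,\xi')\in\R\times\R^2$:
\begin{equation}\label{S}
\begin{aligned}
\phi_f:&\quad\sigma=f',&S[\xi]&=-\tfrac12|y|^2f'''\xi_1^2,\\
\psi_g:&\quad\sigma=-y\cdot g'',&S[\xi]&=\xi_1\,\xi'\cdot\big(\tfrac12|y|^2g'''-(y\cdot g''')y\big).
\end{aligned}
\end{equation}
In both cases $S$ is quadratic in $y$. Under the simultaneous reflection $(x,y)\mapsto(x,-y)$ of $p$, $q$ and $v$, the function \eqref{k2} is even for $\phi_f$ and odd for $\psi_g$.

\subsection{Model Case: A Flat Neck}

From now on, $f\in C_c^\infty((-2,2))$ is fixed with $f(x)=x$ on $[-1,1]$. Thus $\phi_f(p)=p$ on $B_1(0)$, and $\phi_f$ is supported in $B_3(0)$. Let $\cR=\{1/4\le|t|\le8\}$ and $\gamma^*=(x^*,y^*):=\gamma/|\gamma|^2$. We introduce the non-negative measures:
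\[
d\mu:=(1-x')\,ds\ \text{ on }I_4,\qquad d\mu^*:=\big(|(\gamma^*)'|+(x^*)'\big)\,dt\ \text{ on }\{|t|\ge4\}.
\]
They measure the excess length of the inner arc and of the inverted outer arc. Let $m:=\mu(I_{1/4})$, and let $m^*$ be the total mass of $\mu^*$.

\begin{lem}\label{neck}
Let $\gamma_n$ be $\eps_n$-normalised knots with $L_n\to\infty$ and $\eps_n\to0$. Assume that $\beta(t,\rho)\le\eps_n$ for $t\in\cR$ and $\eps_n^2\le\rho\le1$, and set $\theta=\eps_n|\log\eps_n|$. Then $\gamma_n(t)\to te_1$ locally uniformly, and for large $n$:
\[
\delta E(\phi_f)\ge m\,m^*-C\theta^2,\qquad\int|\phi_f(\gamma_n)^\perp|^2\,ds\le C(m+\theta^2).
\]
\end{lem}

\begin{proof}
We drop the index $n$. By \eqref{growth}, any limit is an injective unit speed curve in the axis, hence equal to $te_1$. Together with \eqref{bilip}, this gives $|\gamma(t)|\ge\max(3,c|t|)$ for $|t|\ge4$ and large $n$.

\emph{Step 1: The neck has small excess length.} Choose a dyadic $\rho\in[\eps^2,2\eps^2)$ and let $I=I_\rho(t)$ with $t\in\cR$. By \eqref{osc}, the mean square oscillation of $y$ on $I$ is at most $C\rho^2\theta^2$. Since $y$ is $1$-Lipschitz, $(y')_I\to0$ uniformly in $t$. As $|u_I|\ge1/\Lambda$, the mean $(x')_I$ does not vanish. It has one sign on each component of $\cR$, and this sign is positive because $x(t)\to t$.

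On $I$, the function $y$ differs from an affine function of slope $(y')_I$ by at most $C\rho\,\omega(I)^{1/2}$. Hence $|(y')_I|^2\le C(\theta^2+\omega(I))$, and:
\[
1-(x')_I\le1-(x')_I^2=\omega(I)+|(y')_I|^2\le C\big(\theta^2+\omega(I)\big).
\]
Cover $\cR$ by such intervals with bounded overlap. Using \eqref{quad}, \eqref{growth} and $|y'|^2\le2(1-x')$, we obtain:
\begin{equation}\label{H1}
\int_\cR(1-x')\,ds+\|y\|_{H^1(\cR)}^2\le C\theta^2 .
\end{equation}
Since $|\phi_f^\perp|\le C(|y|+|y'|)$, the second claim follows. Moreover, $S$ is supported in $\cR$, so the error in Lemma \ref{rewrite} is at most $C\theta^2$.

\emph{Step 2: Projection to the axis.} On the axis, the kernel is:
\[
k_0(x,\tilde x)=\frac1{(x-\tilde x)^2}\Big(f'(x)+f'(\tilde x)-2\,\frac{f(x)-f(\tilde x)}{x-\tilde x}\Big).
\]
Let $s,t\in I_4$. The evenness of \eqref{k2} gives:
\[
|k_{\phi_f}(\gamma(s),\gamma(t))-k_0(x(s),x(t))|\le C\Big(|y(s)|^2+|y(t)|^2+\frac{|y(s)-y(t)|^2}{|s-t|^2}\Big).
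\]
Both kernels vanish if $s,t\in I_{3/4}$. For all other pairs, either $|s-t|\ge1/2$ or the interval between $s$ and $t$ lies in $\cR$. By \eqref{growth} and \eqref{H1}, the total error is at most $C\theta^2$.

Next, let $p=\gamma(s)$ with $|x(s)|<2$, $s\in I_4$, and $q=\gamma(t)$ with $|t|\ge4$. Put $q^*=q/|q|^2$ and:
\[
G(p,q^*):=\frac{|q|^2}{|p-q|^2}=\frac1{1-2p\cdot q^*+|p|^2|q^*|^2}.
\]
By \eqref{k1} and \eqref{S}:
\[
|q|^2k_{\phi_f}(p,q)=f'(x(s))\,G+\phi_f(p)\cdot\nabla_pG+O(|y(s)|^2).
\]
The first two terms are smooth on $\{|p|\le5/2,\ |q^*|\le1/3\}$ and even under the reflection. Therefore:
\[
|q|^2k_{\phi_f}(p,q)=k_1(x(s),x^*(t))+O\big(|y(s)|^2+|y^*(t)|^2\big),\qquad k_1(x,\xi):=\partial_x\frac{f(x)}{(1-x\xi)^2}.
\]
Here $k_1=0$ for $|x|\ge2$, in which case $k_{\phi_f}(p,q)$ vanishes too. The measure $dt^*:=|\gamma(t)|^{-2}dt$ on $\{|t|\ge4\}$ has bounded mass, and \eqref{growth} gives $\int|y^*|^2dt^*\le C\int|y|^2|t|^{-6}dt\le C\eps^2$. Pairs with both parameters outside $I_4$ do not contribute. Altogether:
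\begin{equation}\label{projected}
\delta E(\phi_f)=\iint_{I_4\times I_4}k_0\,ds\,dt+2\iint_{I_4\times\{|t|\ge4\}}k_1\,ds\,dt^*+O(\theta^2).
\end{equation}

\emph{Step 3: The straight line does not contribute.} We write $ds=dx+d\mu$ and $dt^*=-dx^*+d\mu^*$. Let $a_\pm=x(\pm4)$. By \eqref{H1}, we have $x^*(\pm4)=1/a_\pm+O(\theta^2)$. The function $k_0(x,\cdot)$ has the continuous primitive:
\[
\tilde x\mapsto\frac{f'(x)}{x-\tilde x}-\frac{f(x)-f(\tilde x)}{(x-\tilde x)^2},
\]
so its integral over $\R$ vanishes. Also, $\tilde x^2k_0(x,\tilde x)=k_1(x,1/\tilde x)$ for $|\tilde x|\ge3$, and $\int k_1(x,\xi)\,dx=0$. Thus:
\[
P(x):=\int_{a_-}^{a_+}k_0(x,\tilde x)\,d\tilde x=-\int_{1/a_-}^{1/a_+}k_1(x,\xi)\,d\xi,\qquad\int_{a_-}^{a_+}P\,dx=0 .
\]
The first term in \eqref{projected} is therefore $2\int P\,d\mu+\iint k_0\,d\mu\,d\mu$. The second is $-2\int P\,d\mu+2\iint k_1\,d\mu\,d\mu^*+O(\theta^2)$. The terms containing $P$ cancel.

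By \eqref{H1}, we may now restrict $\mu$ to $I_{1/4}$ at the cost of $C\theta^2$. There we have $|x|\le1/3$, so that $k_0=0$ and:
\[
k_1(x,\xi)=\frac{1+x\xi}{(1-x\xi)^3}\ge\frac12\qquad\text{for }|\xi|\le\frac13 .
\]
This proves the first claim.
\end{proof}

\section{The M\"obius Gradient Flow in a General Knot Class}

\subsection{Regularity Lemma}

We call $\phi\in C_c^\infty(B_r(\gamma(s));\R^3)$ a \emph{unit field at $(s,r)$} if $\|D^j\phi\|_{L^\infty}\le r^{1-j}$ for $0\le j\le3$. The scale invariant size of the first variation is:
\[
\cN(s,r):=\sup\{|\delta E(\phi)|\ |\ \phi\text{ is a unit field at }(s,r)\}.
\]
A positive continuous function $W$ on $\R/L\Z\times(0,L/2]$ is called a \emph{weight} if, for all $\rho\le r$:
\begin{align}
W(s,r)&\le(r/\rho)^{9/10}\,W(s,\rho),\label{W1}\\
\frac1r\int_{I_r(s)}W(t,\rho)^2\,dt&\le50\,(r/\rho)^{9/5}\,W(s,r)^2 .\label{W2}
\end{align}

\begin{lem}\label{regularity}
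There are $\delta\in(0,\min(\delta_1,1))$ and $C$, depending only on $M$, with the following property. Let $W$ be a weight such that $\beta/W$ is bounded, and assume:
\begin{equation}\label{hyp}
\omega(I_r(s))\le\delta\quad\text{and}\quad\cN(s,r)\le W(s,r)\qquad\text{whenever }W(s,r)\le1 .
\end{equation}
Then $\beta\le CW$ everywhere.
\end{lem}

No smallness of the energy is assumed. The lemma thus applies to arcs which contain much smaller knots.

\begin{proof}
\emph{Step 1: Blow-up.} Suppose that there are counterexamples $\gamma_n,W_n$ with $\delta=1/n$ and $\sup\beta/W_n\ge n$. Choose a point at which the ratio is at least half its supremum, and shift and rescale so that this point is $(0,1)$. With $\eps_n:=\beta(0,1)$, we have:
\begin{equation}\label{ratio}
\beta\le2\eps_nW_n/W_n(0,1),\qquad W_n(0,1)=o(\eps_n).
\end{equation}
By \eqref{W1}, $\gamma_n$ is $2\eps_n$-normalised after a rigid motion. As $\beta\le1$, we have $W_n(0,1)\to0$. So \eqref{hyp} applies at $(0,R)$ for bounded $R\ge1$ and large $n$. The whole circle has $\omega=1$, hence $L_n\to\infty$. It also follows that $\eps_n\to0$, that $\gamma_n(t)\to te_1$ locally uniformly, and that:
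\begin{equation}\label{small}
\delta E(\psi_g)=o(\eps_n)\qquad\text{for every fixed }g\in C_c^\infty(\R;\R^2).
\end{equation}

By \eqref{ratio}, \eqref{W1} and \eqref{W2}, we have $\|\beta(\cdot,\rho)\|_{L^2(I_R)}\le C_R\eps_n\rho^{-9/10}$ for $\rho\le1$. Taking the $L^2$-norm of \eqref{osc} in $t$, with $\rho$ comparable to $|h|$, yields:
\begin{equation}\label{translate}
\|D_hy_n\|_{L^2(I_R)}\le C_R\,\eps_n|h|^{1/10}\qquad\text{for }|h|\le1/4 .
\end{equation}
Along a subsequence, $y_n/\eps_n$ therefore converges in $L^2_{loc}$ to some $Y$, and $\int_{I_R}|Y|^2\le CR^{24/5}$ for $R\ge1$.

\emph{Step 2: The limit equation.} Fix $g$ and allow constants to depend on it. Since $y_n$ is $1$-Lipschitz, \eqref{growth} gives $|y_n|\le C_R\eps_n^{2/3}$ on $I_R$. By \eqref{S}:
\[
\|S\|_{L^\infty}\le C\eps_n^{4/3},\qquad\|S\|_{L^2}\le C\eps_n^{5/3},\qquad\|S'\|_{L^2}\le C\eps_n .
\]
Lemma \ref{rewrite} and \eqref{small} now give $\iint k_{\psi_g}=o(\eps_n)$. For large $R$ and small $\rho$, we split this integral into three parts.

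First, let $s,t\in I_R$ with $|s-t|<\rho$. As \eqref{k2} is odd under the reflection:
\[
|k_{\psi_g}|\le C\Big(|y_n(s)|+|y_n(t)|+\frac{|y_n(s)-y_n(t)|}{|s-t|}\Big).
\]
By \eqref{translate}, these pairs contribute at most $C_R\eps_n\rho^{1/10}$.

Second, let one parameter, say $t$, lie outside $I_R$. The kernel vanishes unless $\gamma_n(s)$ is in the support of $\psi_g$. In that case, \eqref{k1} gives:
\[
|k_{\psi_g}|\le C\big(|y_n(s)|\,|t|^{-2}+|y_n(t)|\,|t|^{-4}\big).
\]
By \eqref{growth}, these pairs contribute at most $C\eps_n/R$.

For the remaining pairs, we expand \eqref{k1} about the axis:
\[
k_{\psi_g}\big((x,y),(\tilde x,\tilde y)\big)=y\cdot\kappa(x,\tilde x)+\tilde y\cdot\kappa(\tilde x,x)+O_{\rho,R}(|y|^2+|\tilde y|^2),
\]
where:
\[
\kappa(x,x+h)=\frac2{h^4}\Big(g(x+h)-g(x)-hg'(x)-\frac{h^2}2g''(x)\Big).
\]
Taking Fourier transforms, one finds $P.V.\int\kappa(x,x+h)\,dh=\frac\pi3(-\Delta)^{3/2}g(x)$. We divide by $\eps_n$ and let $n\to\infty$, then $\rho\to0$ and finally $R\to\infty$. This shows:
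\[
\int_\R Y\cdot(-\Delta)^{3/2}g\,dx=0 .
\]

\emph{Step 3: Conclusion.} For Schwartz functions, $(1+|x|)^4|(-\Delta)^{3/2}g|$ is controlled by finitely many seminorms of $g$. The identity therefore extends to such $g$, and $\hat Y$ is supported at the origin. So $Y$ is a polynomial. Since $24/5<5$, it is affine, say $Y(s)=a+bs$. The $L^2(I_1)$-distance of $\gamma_n$ from the line $\{y=\eps_n(a+bx)\}$ is then $o(\eps_n)$, which contradicts $\beta(0,1)=\eps_n$.
\end{proof}

\subsection{Application of the Regularity Lemma}

We fix $\delta$ as in Lemma \ref{regularity}. Let $\gamma_n$ converge to a curve $\gamma_\infty$ which is not a round circle. By \eqref{quad}, for every sufficiently small $r_0\le1$, the limit satisfies $\omega(I_r(s))\le\delta/2$ for all $s$ and $r\le r_0$. Given such an $r_0$, we define the largest non-flat scale of $\gamma_n$:
\begin{equation}\label{lambda}
\lambda_n:=\sup\big\{r\le r_0\ \big|\ \omega(I_r(s))\ge\delta\text{ for some }s\big\},
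\end{equation}
with $\sup\emptyset=0$. Uniform convergence gives $\lambda_n\to0$. If $\lambda_n>0$, the supremum is attained at some $s$, which we call a \emph{concentration point}.

\begin{prop}\label{dilation}
Assume that $\lambda_n>0$ and that, for some $\nu_n\ge0$ with $\nu_n\to0$:
\begin{equation}\label{Nbound}
\cN(s,r)\le\nu_n+r\qquad\text{for all }s\text{ and }\lambda_n^4\le r\le r_0 .
\end{equation}
Let $s_n$ be arbitrary parameters. Then, for large $n$, there are radii $r_n\in[\lambda_n^{5/8},\lambda_n^{3/5}]$, points $p_n$ with $|p_n-\gamma_n(s_n)|=o(r_n)$ and numbers $m_n\ge0$, such that the fields $\phi_n(p):=r_n\phi_f((p-p_n)/r_n)$, formed with a suitable axis, satisfy:
\begin{align}
\delta E(\phi_n)&\ge c_*m_n-o(\lambda_n+\nu_n),\label{force}\\
\int|\phi_n(\gamma_n)^\perp|^2\,ds&\le Cr_n^2\,(m_n+\lambda_n+\nu_n).\label{normal}
\end{align}
Here $c_*>0$ may depend on the sequences, but not on $n$. If the $s_n$ are concentration points, then $m_n\ge\delta\lambda_n$.
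\end{prop}

Observe that $\phi_n(p)=p-p_n$ on $B_{r_n}(p_n)$, and that $\phi_n/C$ is a unit field at $(s_n,4r_n)$.

\begin{proof}
Let $Z_n$ be as in \eqref{Z} and define:
\[
W_n(s,r)^2:=2\nu_n^2+2\Big(\frac r{r_0}\Big)^{9/5}+\frac{\lambda_n^4}r+\sum_{z\in Z_n}\Big(\frac{2\lambda_n}{r+|s-z|}\Big)^{14/5}.
\]
Conditions \eqref{W1} and \eqref{W2} hold term by term. For the terms of the sum, \eqref{W2} follows from $|t-z|\ge(r+|s-z|)/3$ on $I_r(s)$ if $|s-z|\ge2r$. Otherwise, it follows from $\int_\R(\rho+|t|)^{-14/5}dt=\frac{10}9\rho^{-9/5}$.

If $W_n(s,r)\le1$, then $\lambda_n^4\le r\le r_0$, and either $r\ge\lambda_n$ or $I_r(s)\cap Z_n=\emptyset$. Thus \eqref{hyp} holds. As $\gamma_n$ is of class $C^2$, the ratio $\beta/W_n$ is bounded for each $n$. Lemma \ref{regularity} gives $\beta\le CW_n$.

The number of points of $Z_n$ is bounded. We can therefore choose $r_n\in[\lambda_n^{5/8},\lambda_n^{3/5}]$ such that no $z\in Z_n$ has $r_n/8\le|z-s_n|\le16r_n$. Notice that:
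\[
r_n^{9/5}+(\lambda_n/r_n)^{14/5}\le2\lambda_n^{21/20}.
\]
Put $\eps_n=C'(\nu_n+\lambda_n^{21/40})$ with $C'=C'(M,r_0)\ge1$ large. Then $\beta(s_n,Rr_n)\le\eps_nR^{9/10}$ for $R\ge1$, and:
\[
\beta(t,\rho)\le\eps_n\qquad\text{for }r_n/4\le|t-s_n|\le8r_n,\quad\lambda_n^2\le\rho\le r_n .
\]
Since $r_n\eps_n^2\ge\lambda_n^2$, Lemma \ref{neck} applies to $\gamma_n$ rescaled by $1/r_n$. The axis is $\ell(s_n,r_n)$, with direction $e_n$, and the origin $p_n$ is the projection of $\gamma_n(s_n)$ to it. We have $\theta^2=o(\lambda_n+\nu_n)$. Set:
\[
m_n:=r_nm=\int_{I_{r_n/4}(s_n)}(1-e_n\cdot u_n)\,ds .
\]
At a concentration point, with $I=I_{\lambda_n}(s_n)$, this is at least $2\lambda_n(1-|(u_n)_I|)\ge\delta\lambda_n$. Estimate \eqref{normal} follows by scaling. So does \eqref{force}, once we know that $m^*\ge c_*r_n$.

With $\tilde\gamma_n=(\gamma_n-p_n)/|\gamma_n-p_n|^2$, we have:
\[
\frac{m^*}{r_n}=\int_{|t-s_n|\ge4r_n}\big(|\tilde\gamma_n'|+e_n\cdot\tilde\gamma_n'\big)\,dt .
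\]
Suppose that this tends to zero along a subsequence, on which we may assume $s_n\to s_\infty$ and $e_n\to e_\infty$. The integrand is non-negative and the tangents converge in $L^2$. Hence the inversion of $\gamma_\infty$ about $\gamma_\infty(s_\infty)$ has the constant direction $-e_\infty$, so it lies on a line. Then $\gamma_\infty$ is a round circle, which we have excluded.
\end{proof}

\subsection{Compactness at a Fixed Time}

\begin{proof}[Proof of Theorem \ref{compact}]
By \eqref{bilip} and the Cauchy--Schwarz inequality, $\cN(s,r)\le Cr^{3/2}$. We choose $r_0$ so small that $\cN(s,r)\le r$ for all $r\le r_0$.

Suppose that $\lambda_n>0$ along a subsequence. We apply Proposition \ref{dilation} at concentration points, with $\nu_n=0$. Since $\cH\gamma_n$ is normal and $m_n\ge\delta\lambda_n$, we find for large $n$:
\[
\frac{c_*}2\,m_n\le\delta E(\phi_n)=\int\cH\gamma_n\cdot\phi_n(\gamma_n)^\perp\,ds\le Cr_n\sqrt{m_n}.
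\]
This gives $\delta\lambda_n\le m_n=O(r_n^2)=O(\lambda_n^{6/5})$, which is impossible.

Hence $\lambda_n=0$ for large $n$. Lemma \ref{regularity} now applies with $W=(r/r_0)^{9/10}$ and yields $\beta(s,r)\le C(r/r_0)^{9/10}$. As $r\to0$, the lines $\ell(s,r)$ tend to the tangent line. Summing \eqref{lines} over dyadic scales, we see that the tangent lines at $s$ and $t$ make an angle of at most $C(|s-t|/r_0)^{9/10}$. As $u_n$ is continuous, this is the claimed bound. Consequently, $\gamma_n$ converges in $C^1$, and the knot type is eventually that of the limit.
\end{proof}

\subsection{An Energy Barrier}

Theorem \ref{compact} leaves the possibility that a small knot expands under the flow. To rule this out, we shall start the flow at almost minimisers of a penalised energy.

Let $\gamma_0,K_1,\eps$ be as in Theorem \ref{main} and put $K=K_0\#K_1$. After a $C^1$-small perturbation, we may assume that $\gamma_0$ contains a straight segment. In particular, it is not a round circle. We denote its length by $L_0$.

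Into the segment we insert a copy, scaled by $\lambda$, of a fixed smooth long knot of type $K_1$ which is straight outside a ball. This gives knots $\gamma^\lambda$ of type $K$ which converge to $\gamma_0$ as $\lambda\to0$. They satisfy \eqref{bilip} uniformly, and their tangents have bounded seminorm $[\,\cdot\,]$ by scale invariance. So $E(\gamma^\lambda)\le M_0$ for some $M_0$, by \eqref{half}. The group of $K_1$ is non-abelian and injects into that of $K$, see Appendix A. Hence $w(\gamma^\lambda)\to0$. We set $M:=M_0+1$.

We measure the distance from $\gamma_0$ by the filling area:
\[
\cF(\gamma):=\sup\Big\{\int_\gamma F\cdot dp-\int_{\gamma_0}F\cdot dp\ \Big|\ F\in C^\infty(\R^3;\R^3),\ |\operatorname{curl}F|\le1\Big\}.
\]
By Stokes' theorem, $\cF$ changes along a family of curves by at most the area swept out. In particular, it is continuous under convergence of knots.

If $E(\gamma_n)\le M$ and $\cF(\gamma_n)\to0$, then $\gamma_n\to\gamma_0$ up to shifts of the parameter. Indeed, after translation and rescaling to unit length, a subsequence converges to an embedded closed curve, which defines a non-zero current. So $L_n\to\infty$ would force $\cF(\gamma_n)\to\infty$. As $\gamma_n\to\gamma_0$ in the sense of currents, the curves neither shrink to a point nor escape to infinity. Every limit is an embedded curve with the same current as $\gamma_0$, which proves the assertion.

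We may therefore fix $A$ so large that the functional:
\[
J:=E+A\cF
\]
has the following property: all knots with $J\le M$ have length in $[L_0/2,2L_0]$ and lie within Hausdorff distance $\eps$ of $\gamma_0$, and no limit of such knots is a round circle. From now on, all knots have type $K$. Define:
\[
J(b):=\inf\{J(\gamma)\ |\ w(\gamma)\le b\},\qquad J_0:=\lim_{b\downarrow0}J(b)\le M_0 .
\]

\begin{prop}\label{barrier}
There is $b_0>0$ such that every sequence of knots with $w(\gamma_n)\le b_0$ and $\limsup J(\gamma_n)\le J_0$ satisfies $w(\gamma_n)\to0$.
\end{prop}

\begin{proof}
Suppose that there is no such $b_0$.

\emph{Step 1: A penalised problem.} For small $b>0$, let $\alpha_b:=2(J_0-J(2b))+b$, which tends to zero with $b$, and let $Q_b(d):=\alpha_b(\log(2d/b))_+$. We consider:
\[
i_b:=\inf\{J(\gamma)+Q_b(w(\gamma))\ |\ w(\gamma)\le2b\}\le J_0 .
\]
On $\{b\le w\le2b\}$, the functional is at least $J(2b)+\alpha_b\log2>J_0$. If $i_b<J_0$, then $w$ is bounded away from zero along any minimising sequence. If $i_b=J_0$, the failure of the proposition for $b_0=b/2$ provides a minimising sequence with this property. In both cases, there is a minimising sequence with $c_b\le w\le b$ for some $c_b>0$.

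Put $\eta=c_b^{20}$. Choose a knot $\gamma$ from this sequence and a witness $X$ such that $\diam X\le\frac{11}{10}w(\gamma)$ and $J(\gamma)+Q_b(\diam X)\le i_b+\eta^2$. On the ball $\|\chi\|_{C^3(\R^3;\R^3)}\le1/10$, the function:
\[
\chi\mapsto J\big((\id+\chi)\circ\gamma\big)+Q_b\big(\diam(\id+\chi)(X)\big)
\]
is continuous and bounded below by $i_b$. By Ekeland's principle \cite{Ek}, there is $\chi_b$ with $\|\chi_b\|_{C^3}\le\eta$ which minimises the sum of this function and $\eta\|\chi-\chi_b\|_{C^3}$.

Now let $b=b_n\to0$. We denote by $\gamma_n,X_n$ the images of $\gamma,X$ under $\id+\chi_{b_n}$, and by $\alpha_n,\eta_n$ the corresponding parameters. Then $J(\gamma_n)\le M$, and $d_n:=\diam X_n$ satisfies:
\[
d_n\to0,\qquad d_n\le2w(\gamma_n),\qquad\eta_n\le(2d_n)^{20}.
\]
We compare $\id+\chi_{b_n}$ with $(\id+\tau\phi)\circ(\id+\chi_{b_n})$ and let $\tau\to0$. For every $\phi\in C_c^\infty$, this gives:
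\begin{equation}\label{ek1}
|\delta E(\phi)|\le\alpha_n\|D\phi\|_{L^\infty}+A\int_{\gamma_n}|\phi|\,ds+C\eta_n\|\phi\|_{C^3}.
\end{equation}
If $\id+\tau\phi$ does not increase the diameter of $X_n$ for small $\tau>0$, then also:
\begin{equation}\label{ek2}
\delta E(\phi)\ge-A\int_{\gamma_n}|\phi|\,ds-C\eta_n\|\phi\|_{C^3}.
\end{equation}

\emph{Step 2: The first variation is small.} A subsequence of $\gamma_n$ converges, and the limit is not a round circle. Choose $r_0$ as in Section 4.2 with $2\Lambda Ar_0\le1$, and define $\lambda_n$ by \eqref{lambda}. By Lemma \ref{topo}, we have $\lambda_n\ge d_n$ and $X_n\subset\overline B_{2\lambda_n}(\gamma_n(s_n))$ for some $s_n$.

A unit field $\phi$ at $(s,r)$ with $\lambda_n^4\le r\le r_0$ satisfies $\int_{\gamma_n}|\phi|\,ds\le2\Lambda r^2$ and $\eta_n\|\phi\|_{C^3}\le C\lambda_n^{12}$. Hence \eqref{ek1} shows:
\[
\nu_n:=\sup\big\{(\cN(s,r)-2\Lambda Ar^2)_+\ \big|\ s\in\R/L_n\Z,\ \lambda_n^4\le r\le r_0\big\}\to0 ,
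\]
and \eqref{Nbound} holds.

Let $\phi_n$ be given by Proposition \ref{dilation} for the parameters $s_n$. On $X_n$, it equals $p-p_n$. So \eqref{ek2} applies to $\pm\phi-2\phi_n$ for every unit field $\phi$ as above. Using $r_n^2=o(\lambda_n)$ and then \eqref{force}, we find, uniformly in $\phi$:
\[
|\delta E(\phi)|-2\Lambda Ar^2\le-2\,\delta E(\phi_n)+o(\lambda_n)\le o(\lambda_n+\nu_n).
\]
This is where the sign in \eqref{force} is essential. We conclude that $\nu_n=o(\lambda_n)$.

\emph{Step 3: Conclusion.} We apply Proposition \ref{dilation} again, now at concentration points. The resulting fields $\tilde\phi_n$ and radii $\tilde r_n$ satisfy:
\[
c_*\delta\lambda_n-o(\lambda_n)\le\delta E(\tilde\phi_n)\le C(\nu_n+A\tilde r_n^2)=o(\lambda_n),
\]
a contradiction.
\end{proof}

Since every knot has $w>0$, Proposition \ref{barrier} implies that, for some $\eta_0\in(0,1)$:
\begin{equation}\label{gap}
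J\ge J_0\quad\text{on }\{w\le b_0\},\qquad J\ge J_0+\eta_0\quad\text{on }\{w=b_0\}.
\end{equation}

\subsection{Existence of Finite-Time Singularities}

\begin{proof}[Proof of Theorem \ref{main}]
For $\tau_0>0$, let $\mathcal O(\tau_0)$ be the set of smooth knots of type $K$ with:
\[
w<b_0,\qquad J<J_0+\tau_0 .
\]
This set is $C^2$-open. It is non-empty by the definition of $J_0$ and smooth approximation. For $\tau_0\le1$, its elements lie within Hausdorff distance $\eps$ of $\gamma_0$. It therefore suffices to show that $T\le\tau_0$ on $\mathcal O(\tau_0)$ for all sufficiently small $\tau_0$.

Let $C_1:=1+A^2L_0$ and assume $C_1\tau_0<\eta_0$. Suppose that a solution $\gamma(\tau)$ of \eqref{flow} starts in $\mathcal O(\tau_0)$ and has $T>\tau_0$. As long as $J\le M$, its length is at most $2L_0$. So, for almost every such time:
\[
\frac d{d\tau}J(\gamma(\tau))\le-\|\cH\gamma\|_{L^2}^2+A\sqrt{2L_0}\,\|\cH\gamma\|_{L^2}\le-\frac12\|\cH\gamma\|_{L^2}^2+A^2L_0 .
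\]
Since $J_0+\eta_0<M$, a continuity argument gives, for all $\tau\le\tau_0$:
\[
J(\gamma(\tau))+\frac12\int_0^\tau\|\cH\gamma\|_{L^2}^2\le J_0+C_1\tau_0<J_0+\eta_0 .
\]
By \eqref{gap} and the continuity of $w$, we have $w<b_0$ and $J\ge J_0$ on $[0,\tau_0]$. Hence there is a time at which the solution satisfies:
\[
w<b_0,\qquad J\le J_0+C_1\tau_0,\qquad\|\cH\gamma\|_{L^2}^2\le2C_1 .
\]

If such solutions existed for a sequence $\tau_0\to0$, we would obtain a sequence of smooth knots $\gamma_n$ with these three properties. By Proposition \ref{barrier}, $w(\gamma_n)\to0$. On the other hand, a subsequence converges to a curve which is not a round circle. By Theorem \ref{compact}, this subsequence is bounded in $C^{1,9/10}$, so $w(\gamma_n)$ is bounded away from zero along it. This contradiction proves the theorem.
\end{proof}

\appendix

\section{Proof of Lemma \ref{topo}}

We use the following standard facts, see \cite{BZ}. Let $Q$ be a tame closed $3$-ball whose boundary meets the knot transversally in two points. Then $\pi_1(Q\setminus\gamma)$ is the group of the corresponding summand, and it injects into the knot group. It is non-abelian if the summand is non-trivial. Otherwise, it is infinite cyclic and generated by a meridian.

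Rescale so that $d=1$. A closed unit ball centred on $X$ contains $X$. It must meet the knot, because the loops would otherwise be contractible in the complement. We may thus assume $\gamma(0)=0$ and $X\subset\overline B_2(0)$.

Suppose that $\omega(I)<\delta_1$ for $I=I_{20\Lambda}$, and rotate so that $u_I$ points in the direction $e_1$. Put $\vartheta=1/20$. If $\delta_1$ is small in terms of $\Lambda$, then \eqref{quad} gives $\int_I|u-e_1|<\vartheta$. Hence $|\gamma(t)-te_1|<\vartheta$ on $I$, while $|\gamma|\ge20$ outside $I$.

Let $N(c)$ be the number of $t\in I$ with $x(t)=c$. Then $N\ge1$ between the values of $x$ at the endpoints of $I$, and the area formula yields:
\[
\int_{-4}^4(N(c)-1)\,dc\le\int_I(|x'|-x')\,dt<\vartheta .
\]
By Sard's theorem, every interval of length $\vartheta$ in $[-4,4]$ contains a regular value with $N(c)=1$. Choose such values $c_0<\dots<c_k$ in $[-4,4]$, with $c_0\le-3$, $c_k\ge3$ and gaps at most $2\vartheta$. Let:
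\[
Q_i:=[c_{i-1},c_i]\times\{|y|\le\vartheta\},\qquad Q:=[c_0,c_k]\times\{|y|\le3\}\supset X .
\]
The boundary of each $Q_i$ meets the knot transversally in two points. Moreover, $Q\setminus\gamma$ deformation retracts onto $\bigcup_iQ_i\setminus\gamma$.

If all the groups $\pi_1(Q_i\setminus\gamma)$ were generated by a meridian, then $\pi_1(Q\setminus\gamma)$ would be cyclic by van Kampen's theorem. This is impossible, since $Q$ contains $X$. Therefore some $Q_i$ contains a witness, and:
\[
w(\gamma)\le\diam Q_i\le\sqrt8\,\vartheta<\tfrac12 .
\]
This contradicts $1=d\le2w(\gamma)$. \qed

\end{document}
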